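\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\av}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\ep}{\varepsilon}
\newcommand{\hgt}{\operatorname{ht}}
\numberwithin{equation}{section}

\begin{document}

\title[Joint limit theorems for sums of digits]
{Joint Central and Local Limit Theorems for Sums of Digits of Polynomial Values in Arbitrary Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a central limit theorem for the joint distribution of the digit sums $s_{q_i}(P_i(n))$, $1\le i\le d$, for arbitrary bases $q_i$ and arbitrary polynomials $P_i$, with $n$ running through the integers or the primes. The covariance matrix is explicit, and whenever it is non-singular we obtain the optimal rate of convergence. Under a natural non-degeneracy condition we also prove the local limit theorem, again with optimal error term. As an application, the valuations of a Catalan-like sequence at different primes are shown to be asymptotically normal and independent.
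\end{abstract}

\maketitle

\section{Introduction}

In \cite{DK}, Drmota and Krattenthaler prove that almost all terms of a ``Catalan-like'' sequence, built from factorials $(An)!$ and a rational function, are divisible by any prescribed integer. Legendre's formula
\begin{equation}\label{eq:Leg}
v_p(n!)=\frac{n-s_p(n)}{p-1},
\end{equation}
where $s_q$ is the sum of the digits in base $q$, turns this into a question about digits. Their main theorem is a central limit theorem for $(s_q(A_1n),\dots,s_q(A_dn))$. It comes without a rate, and the covariance matrix is determined for prime $q$. To follow several primes at once one needs several bases, and the natural general object is the vector
\begin{equation}\label{eq:S}
S(n)=\big(s_{q_1}(P_1(n)),\dots,s_{q_d}(P_d(n))\big),
\end{equation}
where the $P_i$ are polynomials.

Several special cases are known. For multiples of $n$ in base $2$, Schmidt \cite{Schmidt} proved the central and Schmid \cite{Schmid} the local limit theorem. Central limit theorems are due to Bassily and K\'atai \cite{BK} for $d=1$, to Drmota \cite{Dr} for coprime bases and distinct degrees, and to Steiner \cite{St} for further families, including arbitrary polynomials in a common base. For $P_i(n)=n$ and pairwise coprime bases, M\"ullner and Shubin \cite{MS1,MS2}, extending \cite{Dr}, recently proved the local theorem for integers and primes, with an error term that is optimal up to a power of $\log\log N$.

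For non-linear polynomials, a local theorem contains Gelfond's problem \cite{Ge} on $s_q(P(n))$ in residue classes. This was solved for squares in \cite{MR}, for large prime bases in \cite{DMR}, and for the parity of $s_2(n^3)$ in \cite{Sp2}. According to \cite[Section~1]{MS1}, a very recent preprint claims a full solution, together with analogues of the equidistribution theorems of \cite{MS1}. We have not seen that preprint, and we claim no priority for Corollary~\ref{cor:res} below.

\medskip
Our aim is to remove all restrictions on bases and degrees. Section~\ref{sec:main} contains the central limit theorem (Theorem~\ref{th:CLT}) and the local limit theorem (Theorem~\ref{th:LLT}) for \eqref{eq:S}, both with optimal error terms. They rest on two estimates for the characteristic function, which are proved in Sections~\ref{sec:exp}--\ref{sec:minor}. In Section~\ref{sec:cat} we return to Catalan-like sequences.

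\section{A central and a local limit theorem}\label{sec:main}

Let $q_1,\dots,q_d\ge2$ be integers. Let $P_i\in\Z[x]$ have degree $D_i\ge1$ and leading coefficient $A_i$, with $P_i(n)\ge0$ for $n\ge1$, and put $D=\max D_i$. Let $\mathcal N$ be the set of positive integers or the set of primes. The symbols $\PP$ and $\E$ refer to the uniform distribution on $\mathcal N\cap[1,N]$. We write
\[
L=\log N,\qquad \LL=\log L,\qquad e(x)=e^{2\pi\mathrm ix},
\]
and $\|x\|$ for the distance from $x$ to $\Z$. Throughout, $N$ is large, constants may depend on the $q_i$ and $P_i$, and $O^*(X)$ means $O(X\LL^{C})$.

For coprime positive integers $a,b$ put $\hgt(a/b)=ab$. Let $E_{ij}$ be the degree of $A_jP_i-A_iP_j$, with $E_{ij}=0$ if this polynomial vanishes. Define $\boldsymbol\mu\in\R^d$ by $\mu_i=(q_i-1)D_i/(2\log q_i)$. If $q_i$ and $q_j$ are multiplicatively independent, put $\Sigma_{ij}=0$. Otherwise they generate a cyclic group $g^{\Z}$ with $g>1$, and we put
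\begin{equation}\label{eq:Sigma}
\Sigma_{ij}=\frac{(q_i-1)(q_j-1)\log g}{12\log q_i\log q_j}\,
\big(\max(D_i,D_j)-E_{ij}\big)\sum_{k\in\Z}\frac1{\hgt(g^kA_i/A_j)}.
\end{equation}
In the latter case we call $i$ and $j$ \emph{related} if $P_i-g^kP_j$ is constant for some $k\in\Z$.

\begin{theo}\label{th:CLT}
The vector $(S(n)-\boldsymbol\mu L)/\sqrt L$ converges in distribution to the centred Gaussian measure $\gamma_\Sigma$ with covariance matrix $\Sigma$. If $\det\Sigma\ne0$, then, uniformly for convex Borel sets $\mathcal C\subset\R^d$,
\[
\PP\left(\frac{S(n)-\boldsymbol\mu L}{\sqrt L}\in\mathcal C\right)=\gamma_\Sigma(\mathcal C)+O\left(\frac1{\sqrt{\log N}}\right).
\]
We have $\det\Sigma\neq0$ whenever no two distinct indices are related.
\end{theo}

The rate is optimal, because each coordinate of $S$ has an atom of mass $\gg L^{-1/2}$. If $q_i=q$ and $P_i(n)=A_in$ with $\gcd(A_i,q)=1$, then \eqref{eq:Sigma} gives $\Sigma_{ij}\log q=(q^2-1)\gcd(A_i,A_j)^2/(12A_iA_j)$. So the formula of \cite{DK} persists for composite $q$. As another example, $s_q(n^2)$ and $s_q(n^2+n)$ have limiting correlation $1/2$.

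Since $s_q(m)\equiv m\bmod(q-1)$, the local theorem involves an arithmetic factor. Let $Q_0=\prod_i(q_i-1)$. For $k\in\Z^d$, let $\mathfrak S(k)$ be $Q_0$ times the proportion of residues $a\bmod Q_0$ with $P_i(a)\equiv k_i\bmod(q_i-1)$ for all $i$. In the case of primes, the proportion is taken among the reduced residues.

\begin{theo}\label{th:LLT}
If no two distinct indices are related, then, uniformly for $k\in\Z^d$,
\[
\PP\big(S(n)=k\big)=\frac{\mathfrak S(k)}{\sqrt{(2\pi L)^d\det\Sigma}}
\exp\left(-\frac{(k-\boldsymbol\mu L)\Sigma^{-1}(k-\boldsymbol\mu L)^{\mathsf T}}{2L}\right)+O\big(L^{-(d+1)/2}\big).
\]
\end{theo}

\begin{cor}\label{cor:res}
If no two distinct indices are related and $\gcd(m_i,q_i-1)=1$ for all $i$, then $S(n)$ is equidistributed in $\prod_i\Z/m_i\Z$, with error $O(N^{-c})$ for some $c>0$.
\end{cor}

The exponent $(d+1)/2$ cannot be improved in general; see \cite{MS2}. Some hypothesis is needed in Theorem~\ref{th:LLT}, since two related indices with the same base give equal rows in $\Sigma$.

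Our starting point is the identity $s_q(m)=(q-1)\sum_{j\ge1}\{m/q^j\}$. For $t\in\R^d$ and $\tau_i=(q_i-1)t_i$ it gives
\begin{equation}\label{eq:saw}
t\cdot S(n)=\sum_{i=1}^d\tau_i\sum_{j\ge1}\big\{P_i(n)/q_i^j\big\}.
\end{equation}
Call the family \emph{separated} if any two bases are equal or multiplicatively independent. Relatedness is then an equivalence relation, and we put
\[
\omega(t)=\max_{\text{classes }I}\Big\|\sum_{i\in I}\tau_i\Big\|.
\]
In general, choose powers $q_i^{b_i}$ that coincide for dependent bases. Replace $(q_i,P_i)$ by the pairs $(q_i^{b_i},q_i^cP_i)$, $0\le c<b_i$, each with coefficient $\tau_i$. The new family is separated, and the quantities \eqref{eq:saw}, $t\cdot\boldsymbol\mu$ and $t\Sigma t^{\mathsf T}$ are unchanged. We define $\omega(t)$ by means of the new family. If no two of the original indices are related, then $\omega(t)=\max_i\|\tau_i\|$.

\begin{lemma}\label{le:pos}
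For a separated family, $t\Sigma t^{\mathsf T}=B_1(t)+\dots+B_D(t)$, where
\[
B_k(t)=\sum_{\substack{i,j:\ q_i=q_j\\E_{ij}<k\le D_i}}\frac{\tau_i\tau_j}{12\log q_i}\sum_{l\in\Z}\frac1{\hgt(q_i^lA_i/A_j)}\ \ge0.
\]
Moreover, $t\Sigma t^{\mathsf T}=0$ if and only if $\sum_{i\in I}\tau_i=0$ for every class $I$.
\end{lemma}

\begin{proof}
The form $B_k$ is block diagonal. A block consists of indices with the same base $q$ whose polynomials have proportional non-zero parts of degree $\ge k$. On the group generated by finitely many primes, the Fourier transform of $1/\hgt(x)=\prod_pp^{-|v_p(x)|}$ is a product of Poisson kernels, and so lies between two positive constants. Summation over $l$ restricts this transform to the characters trivial on $q$. Hence a block is comparable to $\sum_J(\sum_{i\in J}\tau_i)^2$, where $J$ collects the indices of the block with $A_i$ in a given coset of $q^{\Z}$. The sets $J$ are unions of classes, and for $k=1$ they are the classes.
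\end{proof}

In the next two propositions, $\mathcal N$ may also be restricted to a fixed residue class (a reduced one for primes). Put $G(t)=\exp(-2\pi^2L\,t\Sigma t^{\mathsf T})$ and $T=\LL/\sqrt L$.

\begin{prop}\label{pr:major}
We have $\E S=\boldsymbol\mu L+O(1)$. For $|t|\ll T$,
\[
\varphi(t):=\E\,e\big(t\cdot(S-\E S)\big)=G(t)+O^*(1/L).
\]
\end{prop}

\begin{prop}\label{pr:minor}
There is $c>0$ such that $\varphi(t)\ll LN^{-c\,\omega(t)^2}$ for all $t\in\R^d$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{th:CLT}]
The first assertion follows from Proposition~\ref{pr:major}, and the last from Lemma~\ref{le:pos}. Let $\det\Sigma\ne0$. By Lemma~\ref{le:pos}, $\omega(t)\gg|t|$ on some ball $\mathcal B$ around $0$. The two propositions give
\begin{equation}\label{eq:L1}
\int_{\mathcal B}|\varphi(t)-G(t)|\,dt=O^*\big(L^{-d/2-1}\big).
\end{equation}
Let $\Gamma$ be centred Gaussian with covariance $L\Sigma$. Let $\zeta$ be a fixed independent random vector whose characteristic function is smooth and supported in $\mathcal B$. By \eqref{eq:L1}, the densities of $S-\E S+\zeta$ and $\Gamma+\zeta$ differ by $O^*(L^{-d/2-1})$. The second has mass $1-O(1/L)$ in the ball of radius $\LL\sqrt L$, so the total variation distance is $O^*(1/L)$.

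Let $\Delta$ be the distance between the laws of $S-\E S$ and $\Gamma$ over convex sets. Fix $r$ such that $|\zeta|\le r$ with probability at least $3/4$. The $2r$-neighbourhood of the boundary of a convex set has $\Gamma$-measure $O(L^{-1/2})$; see \cite[Section~3]{BR}. Apply the total variation bound to the outer and inner $r$-parallel sets of a convex set, and condition on $\zeta$. This gives $\frac34\Delta-\frac14\Delta\ll L^{-1/2}$. Replacing $\E S$ by $\boldsymbol\mu L$ costs another $O(L^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:LLT} and Corollary~\ref{cor:res}]
Restrict $n$ to a class $a\bmod Q_0$. Then $S_i\equiv P_i(a)\bmod(q_i-1)$ for all $i$. For $k$ satisfying the same congruences,
\[
\PP(S=k)=Q_0\int_{\mathcal B}\varphi(t)\,e\big(t\cdot(\E S-k)\big)\,dt,\qquad \mathcal B=\{t:\max|\tau_i|\le\tfrac12\}.
\]
On this box $\omega(t)\gg|t|$, so \eqref{eq:L1} holds. Thus the integral is the density of $\Gamma$ at $k-\E S$, up to $O^*(L^{-d/2-1})$. That density has gradient $O(L^{-(d+1)/2})$, so we may replace $\E S$ by $\boldsymbol\mu L$. Summing over $a$, with the prime number theorem in progressions in the case of primes, we obtain the theorem. The corollary follows from Proposition~\ref{pr:minor} with $t_i\in m_i^{-1}\Z$.
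\end{proof}

It remains to prove the propositions. From now on the family is separated.

\section{Exponential sums and the mean value}\label{sec:exp}

We write $\av$ for uniform averages. The following form of Weyl's inequality results from \cite[Proposition~2.2]{GT} after one application of the Cauchy--Schwarz inequality.

\begin{lemma}\label{le:Weyl}
Let $\phi$ be a real polynomial in integer variables $x_i\in[1,X_i]$, divided into outer and inner ones. For a monomial $z$, let $\theta_z$ be its coefficient and $|z|$ its maximum. There is $C$, depending only on the degree and the number of variables, with the following property. If $0<\delta<1/2$, $\min X_i\ge\delta^{-C}$ and $\av_{\rm outer}|\av_{\rm inner}e(\phi)|\ge\delta$, then some positive integer $b\le\delta^{-C}$ satisfies $\|b\theta_z\|\le\delta^{-C}/|z|$ for all $z$ containing an inner variable.
\end{lemma}

\begin{lemma}\label{le:Vau}
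There is $C\ge100$ such that the following holds. Let $|f|\le1$, $N^{-1/C^2}\le\delta\le1/L$, $1\le M_0\le N^{1/10}$ and $|\E f|\ge\delta$. Then, for $f_1(n)=f(n)e(\rho n)$ with a rational $\rho$ of bounded denominator, one of the following is true.
\begin{enumerate}
\item[(I)] $|\av_{n\le X}f_1(mn)|\ge\delta^C$ for some $m\le M_0$ and $X$ with $\delta^CN\le mX\le N$.
\item[(II)] $\av_{m,m'\le M_1}|\av_{n\le X}f_1(mn)\overline{f_1(m'n)}|\ge\delta^C$ for some $M_1\in[M_0,2N^{2/3}]$ and $X$ with $\delta^CN\le M_1X\le2N$.
\end{enumerate}
In both cases $X\ge N^{3/10}$.
\end{lemma}

\begin{proof}
Detect the residue class by additive characters. For integers, (I) holds with $m=1$. For primes, use partial summation and Vaughan's identity with both cut-offs equal to $N^{1/3}$; see \cite[Section~13.4]{IK}. One of $O(L)$ sums
\[
\sum_{M_1/2<m\le M_1}\ \sum_{n\le N'/m}\alpha_m\beta_nf_1(mn)\qquad(M_1\le2N^{2/3},\ N'\le N)
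\]
then has modulus at least $\delta^{O(1)}N$. The coefficients are bounded by $L$ times the divisor function, and $\beta_n=1$ if $M_1\le N^{1/3}$. If $M_1\le M_0$, we get (I). Otherwise two applications of Cauchy--Schwarz remove $\beta_n$ and $\alpha_m$. The range of $n$ is now an initial interval depending on $m,m'$. Rounding its length to a multiple of $\delta^{C'}N/M_1$ and using the pigeonhole principle, we get (II).
\end{proof}

\begin{lemma}\label{le:minor}
Let $\theta(x)=\sum_{k\le D}\theta_kx^k$ and $V\ge C\LL$, with $C$ large. Suppose that
\begin{equation}\label{eq:minor}
e^VN^{-k}\le|\theta_k|\le e^{-V}\qquad\text{for some }k\ge1.
\end{equation}
Then $\E\,e(\theta(n))\ll e^{-cV}$. This remains true if we add to $\theta$ a rational polynomial of degree $\le D$ with common denominator $\le e^{V/4}$. For integers it holds for all $V\ge1$.
\end{lemma}

\begin{proof}
Suppose that the average has modulus at least $\delta=e^{-cV}$. Apply Lemma~\ref{le:Vau} with $M_0=\delta^{-C'}$, and then Lemma~\ref{le:Weyl}; for integers the latter suffices. If $c$ is small, we obtain $b\le e^{V/2}$ with $\|b\theta_k\|\le e^{V/2}N^{-k}$. This contradicts \eqref{eq:minor}.
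\end{proof}

Let $\psi(x)=\{x\}-\frac12$. By Vaaler \cite{Va}, for each $H$ there is a polynomial $\psi_H(x)=\sum_{0<|h|\le H}c_he(hx)$ with
\begin{equation}\label{eq:Vaaler}
|\psi(x)-\psi_H(x)|\le\frac1{2H+2}\sum_{|h|\le H}\Big(1-\frac{|h|}{H+1}\Big)e(hx).
\end{equation}
Here $-2\pi\mathrm ihc_h$ is even in $h$, lies in $[0,1]$, and equals $1+O(h^2/H^2)$.

A \emph{position} is a pair $u=(i,j)$ with $j\ge1$. Its \emph{height} is $x_u=j\log q_i$, and we put $\alpha_u=P_i/q_i^j$ and $\tau_u=\tau_i$.

We can now prove that $\E S=\boldsymbol\mu L+O(1)$. The positions with $x_u>D_iL$ contribute $O(1)$ to $S_i$. For the others it suffices to show
\[
\E\,\psi(\alpha_u)\ll e^{-c\Delta}+1/L,\qquad \Delta=\min(x_u,D_iL-x_u).
\]
This follows from \eqref{eq:Vaaler} with $H=\lceil e^{\Delta/2}\rceil$ and Lemma~\ref{le:minor}, unless we average over primes and $\Delta\ll\LL$. In that case the Siegel--Walfisz theorem reduces the claim to the case of integers, with error $O(1/L)$. Indeed, if $x_u\ll\LL$, then $\psi(\alpha_u)$ has period $L^{O(1)}$, and the condition $\gcd(n,q_i)=1$ describes a fixed union of residue classes. If $D_iL-x_u\ll\LL$, then $\psi(\alpha_u)$ has total variation $L^{O(1)}$ on $[1,N]$.

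\section{The characteristic function near the origin}\label{sec:major}

We add the positions one at a time, from the top down, and treat pairs of nearby positions by linear forms in logarithms. This scheme comes from \cite{MS2}. The optimal error term requires in addition the terms of third order and the extreme positions.

Baker's theorem (see \cite{BW}) gives the following. For fixed bases $r,r'$, integers $|a|,|a'|\le B$ with $B\ge3$, and $j,j'=O(L)$, a non-zero sum $ar^j+a'r'^{j'}$ satisfies
\begin{equation}\label{eq:Baker}
|ar^j+a'r'^{j'}|\ge B^{-C\LL}\max\big(|a|r^j,|a'|r'^{j'}\big).
\end{equation}
Let $W=\LL^w$ with a fixed $w\ge20$. For three terms, a count of the exceptions will be enough.

\begin{lemma}\label{le:three}
Let $r_1,r_2,r_3$ be among the bases, and let $b_1,b_2,b_3$ be integers of modulus at most $e^W$. There are $O(W\sqrt L)$ triples $j=(j_1,j_2,j_3)$ of size $O(L)$ such that $y=r_1^{j_1}r_2^{-j_2}$ and $z=r_1^{j_1}r_3^{-j_3}$ lie in $[e^{-W},e^W]$ and
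\[
0<|b_1+b_2y+b_3z|\le e^{-W^2}.
\]
\end{lemma}

\begin{proof}
If some $b_i$ vanishes, or if two bases coincide so that two terms can be merged, then \eqref{eq:Baker} leaves no solution. Otherwise let $j$ and $j+k$ be solutions, $k\ne0$. Put $\lambda=r_1^{k_1}r_2^{-k_2}$ and $\lambda'=r_1^{k_1}r_3^{-k_3}$. Eliminating $z$, we get
\[
|b_1(\lambda'-1)+b_2(\lambda'-\lambda)y|\le e^{-W^2+O(W)}.
\]
If $\lambda=\lambda'$, then $k_2=k_3=0$ and $|\lambda'-1|\ge1/2$, which is impossible. So $|\lambda-\lambda'|\ge e^{-O(W)}$ by \eqref{eq:Baker}, and $k$ determines $y$ and $z$ up to $e^{-W^2+O(W)}$. By \eqref{eq:Baker} again, $k$ determines $j$. There are $O(LW^2)$ possible differences $k$, and this bounds the number of ordered pairs of distinct solutions.
\end{proof}

Let $|t|\ll T$ and $H=\lceil L^3\rceil$. Call $u=(i,j)$ \emph{inner} if $W\le x_u\le D_iL-W$, and put $X_u=\psi_H(\alpha_u(n))$. For a set $\mathcal U$ of inner positions, let $Z_{\mathcal U}=\sum_{u\in\mathcal U}\tau_uX_u$. We write $Z^{(W)}$ for the sum over all inner positions. Let $f$ be a function with $|f|\le1$ such that
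\begin{equation}\label{eq:f}
\E[f\,e(\theta)]\ll e^{-cW}\quad\text{whenever \eqref{eq:minor} holds with }V=W/2.
\end{equation}
We call a polynomial $\theta$ of degree $\le D$ \emph{visible at level $y$} if $\max(e^{-y},e^WN^{-k})\le|\theta_k|\le e^{-2W/3}$ for some $k\ge1$.

\begin{lemma}\label{le:orth}
If $\theta$ is visible at level $y$ and all heights in $\mathcal U$ are at least $y+\LL^2$, then $\E[f\,e(\theta)e(Z_{\mathcal U})]\ll L^{-10}$.
\end{lemma}

\begin{proof}
Let $R=2\lceil\LL^5\rceil$. Split $\mathcal U$ into $O(\LL)$ classes, in each of which $i$ is fixed and the powers $q_i^j$ differ by factors of at least $4RH$. Consider a product of $R$ variables $X_u$ from one class. If some position occurs exactly once, then every frequency of the product satisfies \eqref{eq:minor} with $k=D_i$ and $V=W/2$. Such products have total expectation $O(L^{2R}e^{-cW})=o(1)$. There are at most $(CRL)^{R/2}$ other products. Hence the $L^R$-norm of $Z_{\mathcal U}$ is $O(\LL T\sqrt{RL})=O(\LL^2\sqrt R)$.

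It follows that $e(Z_{\mathcal U})$ differs in mean by at most $e^{-R}$ from its Taylor polynomial of degree $R-1$. The latter is a combination of phases $e(\xi(n))$ with total weight at most $L^R$, and the coefficients of each $\xi$ are $O(RHe^{-y-\LL^2})$. Now apply \eqref{eq:f} to $\theta+\xi$.
\end{proof}

\begin{lemma}\label{le:rec}
We have $\E[f\,e(Z^{(W)})]=G(t)\,\E f+O^*(1/L)$.
\end{lemma}

\begin{proof}
Number the inner positions $1,2,\dots$ by decreasing height. Put $Z_m=\sum_{l\le m}\tau_lX_l$ and $\varphi_m=\E[f\,e(Z_m)]$. Call $l\le m$ \emph{near} $m$ if $x_l\le x_m+W$, and write $Z_{m-1}=Z_{m'}+U_m$, where $U_m$ collects the near positions. By Taylor's formula,
\begin{multline*}
\varphi_m-\varphi_{m-1}=\E\Big[f\,e(Z_{m'})\Big(2\pi\mathrm i\tau_mX_m\\
-2\pi^2\big(\tau_m^2X_m^2+2\tau_mX_mU_m\big)+K_m\Big)\Big]+O^*(L^{-2}).
\end{multline*}
Here $K_m$ is a combination, with coefficients $O(T^3)$, of the $O^*(1)$ products $X_mX_lX_{l'}$ with $l,l'$ near $m$.

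Each $h\alpha_m$ with $0<|h|\le H$ is visible at level $x_m$. So the linear term is negligible by Lemma~\ref{le:orth}. In particular,
\begin{equation}\label{eq:step}
\varphi_m-\varphi_{m-1}=O^*(1/L)\qquad\text{for all }m.
\end{equation}
Call $m$ \emph{regular} if $|x_m-kL|\ge W^3$ for $1\le k\le D$. This excludes $O^*(1)$ indices. Let $m$ be regular and $k_m=\lceil x_m/L\rceil$. For $l$ near $m$, we may delete from $\alpha_l$ the terms of degree $<k_m$, since they are $O(e^{-W})$ on $[1,N]$. Denote the result by $\alpha_l^*$.

A non-zero polynomial $h\alpha_m^*+h'\alpha_l^*$ with $0<|h|,|h'|\le H$ is visible at level $x_m+C\LL^2$. If $x_l-x_m\ge\LL^2$, this follows by looking at the leading term of $\alpha_m$; otherwise it follows from \eqref{eq:Baker}. Hence the quadratic term contributes $-\beta_m\varphi_{m'}+O(L^{-9})$, where
\[
\beta_m=2\pi^2\Big(\tau_m^2\gamma_{mm}+2\sum_{m'<l<m}\tau_l\tau_m\gamma_{lm}\Big),\qquad
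\gamma_{lm}=\sum_{h\alpha_m^*+h'\alpha_l^*=0}c_hc_{h'}.
\]

In the cubic term, consider a frequency $\theta=h_1\alpha_m^*+h_2\alpha_l^*+h_3\alpha_{l'}^*$. The terms with $\theta=0$ cancel in pairs, since $c_{-h}=-c_h$. If $\theta$ is visible at level $x_m+W^2$, we remove $O^*(1)$ positions from $Z_{m'}$ and apply Lemma~\ref{le:orth}. This gives $\E[f\,e(\theta)e(Z_{m'})]=O^*(T)$. For fixed $h_1,h_2,h_3$, Lemma~\ref{le:three}, applied to a non-zero coefficient of $\theta$, shows that only $O^*(\sqrt L)$ triples $(m,l,l')$ remain. Since $\sum|c_h|=O^*(1)$, the cubic terms of all regular $m$ have total modulus $O^*(LT^4+\sqrt L\,T^3)=O^*(1/L)$.

Put $\beta_m=0$ for irregular $m$. Using \eqref{eq:step}, we obtain
\begin{equation}\label{eq:rec}
\varphi_m=e^{-\beta_m}\varphi_{m-1}+\epsilon_m,\qquad\sum_m|\epsilon_m|=O^*(1/L).
\end{equation}
Let $m=(i,j)$ and $l=(i',j')$. The polynomials $\alpha_m^*$ and $\alpha_l^*$ are proportional exactly if $E_{ii'}<k_m$. If their ratio is $a/b$ in lowest terms, then $(h,h')$ runs through the multiples of $(b,-a)$, so that
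\[
\gamma_{lm}=\frac1{12\,\hgt\big(A_iq_{i'}^{j'}/(A_{i'}q_i^j)\big)}+O(1/H).
\]
For independent bases, $\log\hgt(q_{i'}^{j'}q_i^{-j})\gg j+j'$, so these numbers have bounded sum. For equal bases we sum over $j'-j$ and find, for every $m_0$,
\[
\sum_{m\ge m_0}\beta_m=2\pi^2\int_0^{x_{m_0}}B_{\lceil x/L\rceil}(t)\,dx+O^*(1/L).
\]
By Lemma~\ref{le:pos} these sums are bounded below, and the full sum is $2\pi^2L\,t\Sigma t^{\mathsf T}+O^*(1/L)$. Iterating \eqref{eq:rec} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:major}]
Take $W=\LL^{20}$. By \eqref{eq:Vaaler} and Lemma~\ref{le:minor}, $t\cdot(S-\E S)$ differs in mean by $O(1/L)$ from $Z^{(W)}+B$, where
\[
B=\sum_u\tau_u\big(\{\alpha_u\}-\E\{\alpha_u\}\big)
\]
is a sum over the $O(W)$ positions that are not inner and satisfy $x_u\le D_iL+W$. We have $e(B)=1+2\pi\mathrm iB+O^*(1/L)$. In view of Lemma~\ref{le:rec} with $f=1$, it remains to prove for these $u$ that
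\begin{equation}\label{eq:outer}
\E\big[\{\alpha_u\}\,e(Z^{(W)})\big]=G(t)\,\E\{\alpha_u\}+O^*(T).
\end{equation}
Up to $O(1/L)$ in mean, $\{\alpha_u\}$ is a combination of the functions $f=e(h\alpha_u)$, $|h|\le e^{3W}$, with total weight $O(W)$. For $x_u<W$, use the finite Fourier expansion modulo $q_i^j$. Otherwise use \eqref{eq:Vaaler} with degree $\lfloor e^{3W}\rfloor$, noting that Lemma~\ref{le:minor} applies to $h\alpha_u$ for $|h|\ge e^{2W}$. By Lemma~\ref{le:minor}, each such $f$ satisfies \eqref{eq:f} with $W^2$ in place of $W$. Since $Z^{(W)}-Z^{(W^2)}=O^*(T)$, Lemma~\ref{le:rec} yields \eqref{eq:outer}.
\end{proof}

\section{The characteristic function away from the origin}\label{sec:minor}

Following Spiegelhofer \cite{Sp1}, we remove blocks of digits by repeated use of the Cauchy--Schwarz inequality. For each block this requires a shift of $n$ that leaves the block unchanged. For non-linear polynomials, this imposes too many conditions on the shifts. We therefore use shifts $hq^a$ with a common factor $h$, and choose the exponents $a$ so that most of the conditions coincide. Such a choice is possible because a set can have many differences and few multiple sums, as found by Haight \cite{Ha} and Ruzsa \cite{Ru}. We derive the version that we need from the simplex example of \cite{HRY}.

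\begin{lemma}\label{le:cover}
For each $\eta>0$ there is a finite set $\mathcal A$ of positive integers with the following property. For all large $X$ there is a map $a\colon\Z\cap[0,X)\to\mathcal A$ such that the set
\[
\{x-a(x)-a_1-\dots-a_j:\ 0\le x<X,\ 0\le j<D,\ a_i\in\mathcal A\}
\]
has at most $\eta X$ elements.
\end{lemma}

\begin{proof}
Let $s\ge2$ and $\mathcal A=\{(s+2)^i:1\le i\le s\}$, and let $j\mathcal A$ be the $j$-fold sumset. For $\mathcal S=s\mathcal A$, counting multisets gives
\[
|\mathcal S|=\binom{2s-1}s,\quad|\mathcal S+j\mathcal A|\le2^j|\mathcal S|,\quad|\mathcal A-\mathcal S|\ge s\binom{2s-2}s\ge\frac s3|\mathcal S|.
\]
Put each integer into a random set $\mathcal G$ independently with probability $1/(\sqrt s\,|\mathcal S|)$. If possible, choose $a(x)$ such that $x-a(x)\in\mathcal G-\mathcal S$. This fails with probability at most $e^{-\sqrt s/3}$, and then $a(x)$ is chosen arbitrarily. The expected size of our set is at most
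\[
2^Ds^{-1/2}(X+O_s(1))+Ds^De^{-\sqrt s/3}X.
\]
It remains to take $s$ large.
\end{proof}

The conditions that remain will be met by a theorem of Maynard \cite[Theorem~1.1]{Ma}. It is essential that its exponent does not depend on the number of polynomials.

\begin{lemma}\label{le:May}
There are constants $C_D$ and $C_{D,k}$ with the following property. Let $f_1,\dots,f_k$ be real polynomials of degree $\le D$ with $f_i(0)=0$, and let $0<\rho_i\le1/100$. If $x\ge(\rho_1\cdots\rho_k)^{-C_D}$ and $x>C_{D,k}$, then some positive integer $l<x$ satisfies $\|f_i(l)\|\le\rho_i$ for all $i$.
\end{lemma}

One short range of digits will be kept, and the next lemma provides the cancellation there. Let $q$ be the base of a class at which $\omega=\omega(t)$ is attained. In the lemma and its proof, $i$ runs through the indices with $q_i=q$. For $P_i=\sum_ka_{ik}x^k$, put $\Lambda_i(\xi)=\sum_{k=1}^Da_{ik}\xi_k$. On $(\R/\Z)^D$ define
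\[
\Phi(\xi)=e\Big(\sum_i\tau_i\sum_{0\le j<\lambda}\{q^j\Lambda_i(\xi)\}\Big),\qquad
\mathcal T(\eta)=\int\Delta_{\eta_1}\cdots\Delta_{\eta_s}\Phi(\xi)\,d\xi,
\]
where $\eta=(\eta_1,\dots,\eta_s)$ and $\Delta_{\eta_1}\Phi(\xi)=\Phi(\xi+\eta_1)\overline{\Phi(\xi)}$.

\begin{lemma}\label{le:switch}
Let $s\ge1$. There are $K$ and $c>0$, independent of $t$ and $\lambda$, and a choice of the first $2K$ base-$q$ digits of a point of $[0,1)^{Ds}$, such that $|\mathcal T(\eta)|\le(1-c\omega^2)^{n(\eta)}$. Here $n(\eta)$ counts the multiples $j\in[0,\lambda-2K]$ of $2K$ for which $q^j\eta\bmod1$ begins with the chosen digits.
\end{lemma}

\begin{proof}
On the non-empty cone where all $\Lambda_i>0$, let $V(\xi)$ be the integer vector with entries $\sum_{j\ge1}\lfloor\Lambda_i(\xi)/q^j\rfloor$. Write $\partial$ for additive differences. Let $\mathcal G$ be the group generated by all vectors
\begin{equation}\label{eq:gen}
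\partial_{\eta_1}\cdots\partial_{\eta_s}\partial_vV(\xi)\qquad(\xi,\eta_1,\dots,\eta_s\in\R^D,\ v\in\Z^D)
\end{equation}
for which the $2^{s+1}$ points involved lie in the cone and no $\Lambda_i$ is an integer at any of them. We claim that $\mathcal G$ contains the indicator vector of the class of any index $i_0$.

Let $\Lambda$ be the primitive form of which $\Lambda_{i_0}$ is a positive multiple. Write $\Lambda_i=B_i\Lambda$ for the forms proportional to it. At a generic point of the hyperplane $\Lambda=y$, the function $V$ jumps by the vector $J(y)$ with
\[
J_i(y)=\#\{j\ge1:B_iy/q^j\in\Z\}
\]
for these $i$, and $J_i(y)=0$ for the others. Take $v$ with $\Lambda(v)=1$, take generic $\eta_1,\dots,\eta_s$ in the cone, and move $\xi$ across the hyperplane in \eqref{eq:gen}. This shows that $J(y+1)\equiv J(y)\bmod\mathcal G$ for all large $y$.

Let $R$ be the radical of $q\prod B_i$, and let $y=q^l/B_{i_0}$ with $l$ large. By M\"obius inversion,
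\[
\sum_{m\mid R}\mu(m)J_i(y/m)=\#\{j\ge1:B_iy=q^j\},
\]
which is the required indicator vector. Fix a prime $p\mid q$, and let $m\mid R/p$. The denominator $b$ of $y'=y/(pm)$ is prime to $p$. Choose a positive integer $a\equiv p\bmod b$ prime to $R$. Then $J(py')\equiv J(ay')=J(y')\bmod\mathcal G$. So the terms with $m$ and $pm$ cancel modulo $\mathcal G$, and the claim follows.

Consequently, one of a fixed finite list of vectors \eqref{eq:gen}, say $w$, satisfies $\|\tau\cdot w\|\gg\omega$. Let it arise from $\xi^0,\eta^0,v$, and let $K$ be large. We choose the digits of $q^{-K}\eta^0\bmod1$. Consider an index $j$ counted by $n(\eta)$, and call it \emph{good} for $\xi$ if $q^j\xi$ and $q^{-K}\xi^0$ agree modulo $1$ in their first $2K$ digits. For good $j$,
\[
q^{j+K}(\xi,\eta)\equiv(\xi^0,\eta^0)+O(q^{-K})\pmod{q^K}.
\]
Since $K$ is large, adding $q^{-j-K}v$ to $\xi$ then causes exactly the carries recorded by $V$. It therefore multiplies the integrand of $\mathcal T$ by $e(-\tau\cdot w)$. The corresponding moves at other multiples of $2K$ do not affect the displayed congruence.

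Now perform each of the $n(\eta)$ moves independently with probability $1/2$. This preserves the integral. For fixed $\xi$, every good $j$ contributes a factor $|\cos(\pi\tau\cdot w)|$. For random $\xi$, the indices are good independently with probability $q^{-2KD}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:minor}]
We may assume that $t\in[0,1]^d$. Let $r_1=q,r_2,\dots,r_\nu$ be the distinct bases.

\emph{Step 1: parameters.}
Let $\ep_0=\frac1{100}(2\nu+1)^{-D-1}$. Choose $\ep_1,\ep_2,\ep>0$ in this order, each sufficiently small in terms of the previous ones. Put
\[
Y_i=(2\nu+1)^i\ep_0L\quad(0\le i\le D),\qquad Y_{D+1}=\infty,\qquad H=\lfloor N^{1/10}\rfloor,
\]
and $Q=\prod_{p\mid r_1\cdots r_\nu}p^{\lfloor\ep_1L/\log p\rfloor}=N^{O(\ep_1)}$.

For $u=1,\dots,\nu$ in turn, choose $\mathcal A_u$ by Lemma~\ref{le:cover}, with $\eta$ small in terms of $\ep$ and the previous sets. Then put $\ell_u=\lfloor\lambda_uL\rfloor$, with $\lambda_u>0$ small in terms of all previous choices. The numbers $r_u^{a\ell_u}$, $a\in\mathcal A_u$, are the \emph{directions} of the base $r_u$. Finally, let $M=\lfloor N^{\lambda_0}\rfloor$, with $\lambda_0>0$ smaller still. Put $U=(D\max\mathcal A_1+10)\ell_1\log q$, which is as small a fraction of $\ep L$ as we please.

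The \emph{block} $(u,x)$ consists of the positions $(i,j)$ with $q_i=r_u$ and $x\ell_u<j\le(x+1)\ell_u$. Its height is $(x+1)\ell_u\log r_u$. We need only the boundedly many blocks that cover the heights up to $(D+1)L$, since the rest of \eqref{eq:saw} is $O(1/N)$. Lemma~\ref{le:cover} assigns to each of them a direction $r_u^{a(x)\ell_u}$.

The \emph{target} is the union of the blocks $(1,x)$ of height within $3U$ of $Y_0$. It consists of the exponents $j_-<j\le j_+$, say. Put $j_0=\lfloor Y_0/\log q\rfloor$. Every other block $(u,x)$ receives a \emph{label}. The label is $u$ if the height is at most $Y_0+3U$. Otherwise it is $\nu+i$, where the height lies in $(Y_{i-1},Y_i]$.

Replace $\{y\}$ by the continuous periodic function that agrees with it on $[0,1-1/M]$ and is linear on $[1-1/M,1]$. This turns $e(t\cdot S(n))$ into a product $F(n)$ of one factor per block. We claim that $\E|F-e(t\cdot S)|\ll LM^{-c}$. Indeed, the event $\{P_i(n)/q_i^j\}>1-1/M$ is empty unless $M<q_i^j\ll N^{D_i}$. In that range, majorise it by a Fej\'er kernel of degree $\lfloor M^{1/2}\rfloor$ and apply Lemma~\ref{le:minor} to the frequencies beyond $M^{1/4}$.

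Apply Lemma~\ref{le:Vau} to $F$, with $\delta=|\E F|/L$ and $M_0=N^{\ep_1/(3D)}$; if $\delta$ is too small for this, we are done. It suffices to show that
\begin{equation}\label{eq:goal}
\mathcal S:=\av_{m,m'}|\av_{n\le X}\mathcal F(n)|\ll N^{-c\omega^2},
\end{equation}
where $\mathcal F(n)=F_1(mn)\overline{F_1(m'n)}$ in case (II). In case (I), $m$ is fixed and everything involving $m'$ is omitted.

\emph{Step 2: the conditions.}
Let $h=(h_0,\dots,h_{\nu+D+1})$ have integer entries in $[1,H]$. For each label $\iota\geq1$ and each direction $v$, let $y_{\iota,v}\in[1,M]$ be an integer variable, and let $s$ be the number of these variables. We shall shift $n$ by
\[
\sigma=Q\Big(h_0+\sum_{\iota,v}h_\iota\,v\,y_{\iota,v}\Big)\le N^{1/5}.
\]
From now on, a \emph{monomial} is an expression $z=m^kn^ah^{\mathbf b}$ or $z=m'^kn^ah^{\mathbf b}$ with $a+|\mathbf b|=k\le D$ and $|\mathbf b|\ge1$. Put $z^*=Q^{|\mathbf b|}z$. We impose two kinds of conditions on $(m,m',n,h)$:
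\begin{align}
\big\|z^*vv'r_u^{-(x+1)\ell_u}\big\|&\le r_u^{-2\ell_u},\label{eq:c1}\\
\big\|z^*q^{-j_+}\big\|&\le e^{-10U}.\label{eq:c2}
\end{align}
In \eqref{eq:c1}, $(u,x)$ is a block outside the target, with direction $v$ and label $\iota$; the monomial $z$ contains $h_\iota$; and $v'$ is a product of at most $D-1$ directions of the bases $r_1,\dots,r_u$. In \eqref{eq:c2}, $z$ is any monomial with $|\mathbf b|\ge2$.

Write the distinct conditions as $\|z^*\vartheta\|\le\rho$. By Lemma~\ref{le:cover}, the base $r_u$ gives $O(\eta L/\ell_u)$ of them, with a constant that depends on $\mathcal A_1,\dots,\mathcal A_{u-1}$ but not on $\mathcal A_u$. Hence $\prod\rho^{-1}\le N^\ep$. Define
\[
w(n,h)=\prod\cos(\pi z^*\vartheta)^{2\lceil\rho^{-3}\rceil},\qquad\mathcal W(n)=\av_hw(n,h),
\]
suppressing $m,m'$ from the notation. If a condition fails, then $w\le N^{-10}$. If all conditions hold with $\rho^2$ in place of $\rho$, then $w\gg1$.

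Let $x_0=N^{2C_D\ep}$. For each $h$ with entries at most $H/x_0$, Lemma~\ref{le:May} provides a multiple $lh$, $l<x_0$, of the second kind. Each vector arises at most $x_0$ times in this way. Therefore, for all $m,m',n$,
\begin{equation}\label{eq:lower}
\mathcal W(n)\ge\beta:=N^{-C\ep},
\end{equation}
where $C$ depends only on $D$ and $\nu$.

\emph{Step 3: the frequencies of $w$.}
The weight $w$ is a convex combination of phases $e(\phi)$, where $\phi=\sum_z\theta_zz$. Each condition \eqref{eq:c1} contributes to $Q^{-|\mathbf b|}\theta_z$ a term $\kappa r_u^{-(x+1)\ell_u}$ with an integer $|\kappa|\le e^U$. Call a polynomial $\phi=\sum_z\theta_zz$ \emph{major} if some $b\le N^{\ep_1}$ satisfies $\|b\theta_z\|\le N^{\ep_1}/|z|$ for all $z$. If $\phi$ is not major, then Lemma~\ref{le:Weyl} gives
\begin{equation}\label{eq:nonmajor}
\av_{m,m',n}|\av_he(\phi)|\le N^{-\ep_2}.
\end{equation}
(In case (I), a factor $m^D$ is absorbed into $b$.) For fixed $y$, the same bound holds for $\phi(n-\sigma,h)$. This is because the inverse substitution maps a monomial $z$ to an integer combination of monomials $z'$ with coefficients $O(|z|/|z'|)$.

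Now let $\phi$ be a major frequency of $w$. A monomial $z$ contains at most $D$ of the variables $h_\iota$, so it misses $h_{\nu+i}$ for some $1\le i\le D+1$. Thus $\theta_z=\theta'+\theta''$, where $\theta'$ comes from heights at most $2Y_{i-1}$ and $\theta''$ from heights above $Y_i$. The denominator of $\theta'$ is at most $e^{2\nu Y_{i-1}}$, whereas $|b\theta''|$ and $\|b\theta_z\|$ are both less than $\frac14e^{-2\nu Y_{i-1}}$. It follows that $b\theta'\in\Z$ and $|\theta''|\le N^{\ep_1}/|z|$. The denominator of $\theta'$ is composed of primes dividing $r_1\cdots r_\nu$, so $Q\theta'\in\Z$. We conclude:
\begin{equation}\label{eq:inv}
\parbox{0.8\textwidth}{if $n$ changes by a multiple of $Q$ of size at most $N^{1/5}$, then $e(\phi)$ changes by $O(N^{-1/20})$.}
\end{equation}

\emph{Step 4: shifting $n$.}
Let $\mathcal W^*$ be the (real) contribution of the major frequencies to $\mathcal W$, and put $g=1/\max(\mathcal W^*,\beta)$. By \eqref{eq:lower}, $|1/g-\mathcal W|\le|\mathcal W^*-\mathcal W|$. So \eqref{eq:nonmajor} and \eqref{eq:inv} give, for each $y$,
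\[
\av_{m,m',n}\big|g(n)\,\av_hw(n-\sigma,h)-1\big|\ll\beta^{-1}N^{-\ep_2}.
\]
The same holds with $0$ in place of $\sigma$. Also $g(n+\sigma)=g(n)+O(\beta^{-2}N^{-1/20})$. Let $\Pi$ be the measure on the tuples $(m,m',n,h)$ with density $gw$; its mass is $1+O(N^{-\ep})$. Insert the factor $g(n)\av_hw(n-\sigma,h)$ in \eqref{eq:goal}, replace $n$ by $n+\sigma$, and average over $y$. We obtain
\begin{equation}\label{eq:shift}
\mathcal S\le\int|\av_y\mathcal F(n+\sigma)|\,d\Pi+O(N^{-\ep}).
\end{equation}

\emph{Step 5: removing the blocks.}
Suppose that all conditions hold. Let $(u,x)$ be a block outside the target, with label $\iota$ and direction $v$. Its factor in $F(mn)$ is a function of $\big((mn)^kr_u^{-(x+1)\ell_u}\big)_{k\le D}$ modulo $1$, with Lipschitz constant $O(Mr_u^{\ell_u})$. If $y_{\iota,v}$ is changed, then $m^k(n+\sigma)^k$ changes by an integer combination of the numbers $z^*vv'$ in \eqref{eq:c1}. The coefficients involve only the $y$'s and the directions of later bases, so their total size is at most $r_u^{\ell_u/2}$. Hence this factor is independent of $y_{\iota,v}$, up to $O(1/M)$.

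In the target, \eqref{eq:c2} allows us to drop all terms of degree $\ge2$ in $h$. The constant terms of the $P_i$ are negligible as well. Let $\widetilde\Phi$ be the smoothed version of $\Phi$, with $\lambda=j_+-j_-$, and put
\[
\xi=q^{-j_+}\big((mn)^k\big)_{k\le D},\qquad\zeta_\iota=Qh_\iota q^{-j_+}\big(km^kn^{k-1}\big)_{k\le D}.
\]
Up to $O(1/M)$, the target factor of $F(m(n+\sigma))$ is
\[
\widetilde\Phi\Big(\xi+\zeta_0+\sum_{\iota,v}y_{\iota,v}\,v\,\zeta_\iota\Big).
\]
Let $\Psi(y)$ be this factor times the conjugate of its analogue for $m'$. Apply the Cauchy--Schwarz inequality once in each variable $y_{\iota,v}$. This removes all other blocks, and also the linear phase in $F_1$. Thus \eqref{eq:shift} gives
\[
\mathcal S^{2^s}\ll\av_{y,y'}\int\prod_{\mathbf e\in\{0,1\}^s}\mathcal C^{|\mathbf e|}\Psi(y^{\mathbf e})\,d\Pi+\frac1M.
\]
Here $\mathcal C$ is complex conjugation, and $y^{\mathbf e}$ takes each coordinate from $y$ or $y'$ according to $\mathbf e$. At a cost of $O(1/M)$, we may fix $y,y'$ differing in every coordinate. Put $\eta_{\iota,v}=(y'_{\iota,v}-y_{\iota,v})v\zeta_\iota$.

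The integrand depends on $h_0$ only through $\zeta_0$ and its analogue for $m'$, with Lipschitz constant at most $N^\ep$. Replace it by its Fej\'er mean of degree $\lceil N^{3\ep}\rceil$ in these variables, with error $O(N^{-\ep})$. No condition involves the monomials $m^kn^{k-1}h_0$ or $m'^kn^{k-1}h_0$. A non-zero frequency therefore gives one of them a coefficient of modulus between $N^{-2\ep_0}$ and $N^{-\ep_0/2}$. By Lemma~\ref{le:Weyl}, with $h_0$ as the only inner variable, all such frequencies together contribute $N^{O(\ep)-\ep_2}$. The zero frequency is the integral over the torus, in which we may return from $\widetilde\Phi$ to $\Phi$. So it remains to bound
\begin{equation}\label{eq:last}
\int|\mathcal T(\eta)|\,d\Pi+O(L/M).
\end{equation}

\emph{Step 6: the distribution of $\eta$.}
Let $\kappa\in\Z^{Ds}$ with $0<|\kappa|_\infty\le M^{Ds+1}$. We claim that $\phi+q^{j_+-j_0}\kappa\cdot\eta$ is not major for any frequency $\phi$ of $w$. Consecutive directions have ratio at least $2^{\ell_\nu}$, which exceeds $M^{Ds+3}$. Hence some monomial $m^kn^{k-1}h_\iota$ has a coefficient $Q(aq^{-j_0}+\theta)$, where $a$ is an integer with $0<|a|\le e^U$ and $\theta$ comes from the blocks with label $\iota$. Let $b\le N^{\ep_1}$. There are three cases.

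If $\iota>\nu$, then $\theta\ll e^{-Y_0-2U}$. So $b$ times the coefficient has modulus between $\frac12e^{-Y_0}$ and $\frac12$.

If $\iota=1$, then $\theta\in q^{-j_-}\Z$ and $q^{j_0-j_-}\nmid a$. So the denominator of $aq^{-j_0}+\theta$ is divisible by $p^{j_-}$ for some prime $p\mid q$.

If $2\le\iota\le\nu$, then multiplicative independence gives a prime $p$ with $v_p(q)/\log q>v_p(r_\iota)/\log r_\iota$. The denominator of $\theta$ divides a power of $r_\iota$ not exceeding $e^{Y_0+3U}$. Comparing $p$-adic valuations, we see that the denominator of $aq^{-j_0}+\theta$ is at least $e^{cY_0}$, where $c$ depends only on the bases.

In the last two cases the denominator exceeds $bQ$ and is at most $e^{3Y_0}$. In all three cases, therefore,
\[
\|bQ(aq^{-j_0}+\theta)\|\ge e^{-3Y_0}>N^{\ep_1}/H,
\]
and the claim is proved.

By \eqref{eq:nonmajor} and the Erd\H os--Tur\'an--Koksma inequality, $q^{j_+-j_0}\eta$ has discrepancy $O(M^{-Ds-1})$ with respect to $\Pi$. So its first $\lfloor\log_qM\rfloor$ digits are within total variation distance $O(1/M)$ of independent uniform digits. By Lemma~\ref{le:switch}, the quantity \eqref{eq:last} is $O(M^{-c\omega^2})$. This proves \eqref{eq:goal}.
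\end{proof}

\section{Valuations of Catalan-like sequences}\label{sec:cat}

Let $R$ be a non-zero rational function with rational coefficients, and let $B_i,C_i$ be positive integers with $\sum_{i=1}^rC_i=\sum_{i=1}^sB_i$. Consider
\[
K(n)=R(n)\,\frac{\prod_{i=1}^r(C_in)!}{\prod_{i=1}^s(B_in)!},
\]
omitting the finitely many zeros and poles of $R$. We assume that $r<s$, as is the case for the sequences in \cite{DK}. For a prime $p$ and an integer $A$ prime to $p$, let $c_p(A)$ be the number of $B_i$ in $Ap^{\Z}$ minus the number of $C_i$ in $Ap^{\Z}$. Put
\[
\sigma_p^2=\frac{p+1}{12(p-1)}\sum_{A,A'}c_p(A)c_p(A')\frac{\gcd(A,A')^2}{AA'}.
\]

\begin{theo}
Let $\mathcal P$ be a finite set of primes. Then $\sigma_p>0$, and the variables
\[
\frac{v_p(K(n))-\frac{s-r}2\log_pN}{\sigma_p\sqrt{\log_pN}},\qquad p\in\mathcal P,
\]
converge jointly to independent standard Gaussian variables, for $n\le N$ running through the integers or the primes. If $R=1$, the error over convex sets is $O((\log N)^{-1/2})$.
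\end{theo}

\begin{proof}
By \eqref{eq:Leg},
\[
v_p(K(n))=v_p(R(n))+\frac1{p-1}\sum_Ac_p(A)\,s_p(An).
\]
The first term is bounded in probability, since the proportion of roots of a non-zero polynomial modulo $p^k$ tends to $0$ as $k\to\infty$. No two of the pairs $(p,An)$ are related, so Theorem~\ref{th:CLT} applies with non-singular $\Sigma$. Finally, $\sum_Ac_p(A)=s-r\ne0$, whence $\sigma_p>0$.
\end{proof}

For the Catalan numbers, $s-r=1$, $\sigma_2^2=1/4$, and $\sigma_p^2=(p+1)/(4(p-1))$ for odd $p$.

\end{document}
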